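\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{\textbf{H}\hspace{-0.12cm}}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hyp}[1]{\textbf{H}\ref{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\acc}{acc}

\title{\bf Optimal community recovery in sparse networks with corrupted nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a network of bounded average degree, communities can be estimated in polynomial time above the Kesten--Stigum threshold. For two balanced communities, the largest achievable proportion of correct labels is also known. Much less is known when an adversary rewires a small constant fraction of the nodes. Existing robust methods guarantee either some positive correlation with the truth, or the right error exponent when the signal is strong.

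We show that the optimal accuracy itself is robust. At every signal strength above the threshold, a polynomial-time estimator attains it, up to a loss that vanishes with the fraction $\eps$ of corrupted nodes. The main step is a semidefinite program which recovers the negative eigenspace of the Bethe Hessian of the \emph{uncorrupted} graph with error $O(\eps^\beta)$, for some $\beta>0$. This step applies to low-rank random graph models in general. It gives recovery under node corruptions, down to the Kesten--Stigum threshold, with any fixed number of communities, unknown heterogeneous degrees or mixed memberships.
\end{abstract}

\section{Introduction}

The stochastic block model describes a network whose nodes carry hidden labels, and in which the probability of an edge depends on the labels of its endpoints. It is the standard benchmark for clustering social, biological and communication networks. Such networks are often sparse, and they often contain nodes, such as spam accounts, whose connections follow no model at all.

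\subsection{Thresholds and optimal accuracy}

When the average degree is bounded, a positive proportion of errors is unavoidable. \cite{DKMZ} predicted that efficient estimators beat random guessing above the Kesten--Stigum threshold, and that belief propagation has the best accuracy there for two communities. The first prediction was proved by \cite{Mas} and \cite{MNS18} for two communities, and by \cite{BLM} and \cite{AS} for more general models. The second was proved by \cite{MNS16} for a large signal-to-noise ratio, and by \cite{YP} in general. These algorithms start from statistics of long walks, which a few dense subgraphs can destroy.

\subsection{Robust recovery}

Semidefinite programs tolerate corruptions and approach the threshold as the degree grows \citep{MS}. \cite{DDNS} reached the exact threshold for two communities when a small linear number of edges is modified, and \cite{DDHS} extended this to corrupted nodes. The work closest to ours is that of \cite{MRW}. It uses the Bethe Hessian of \cite{SKZ} to handle edge corruptions in block models with any number of communities. All three results establish \emph{weak recovery}: the output has some positive correlation with the labels. They do not show that this correlation approaches the uncorrupted optimum as the corruption vanishes.

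A second line of work studies the size of the error. \cite{LM} and \cite{DHLSS} obtain the optimal error exponent under node corruptions, in the limit of a large signal-to-noise ratio. This does not determine the accuracy at any fixed ratio. Robust versions of belief propagation have been analyzed on trees with a strong signal \citep{HL}, and robust approximate message passing on dense random matrices \citep{IS}. To our knowledge, it has remained open whether the optimal accuracy on a sparse block model can be reached robustly.

\subsection{Contributions}

We answer this question affirmatively for two communities, in the whole region above the threshold. Weak recovery is not a sufficient starting point, because its errors may be placed by the adversary, whereas the analysis of belief propagation requires random errors. We therefore estimate a different object: the subspace that a spectral method would have returned on the uncorrupted graph. Unlike the labels, this subspace can be estimated almost exactly.

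Section~\ref{sec:model} presents the model and Section~\ref{sec:proc} the estimator. In Section~\ref{sec:upper} we give a deterministic error bound for the subspace (Theorem~\ref{th:det}) and apply it to low-rank random graphs (Theorem~\ref{th:general}). In Section~\ref{sec:opt} we deduce the result on accuracy (Theorem~\ref{th:acc} and Corollary~\ref{cor:opt}). Section~\ref{sec:examples} treats general block models, degree-corrected models and mixed memberships. The proofs are in the appendices.

\paragraph{Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm and $\ip{\cdot}{\cdot}$ for the Euclidean and trace inner products. The smallest singular value of a matrix $M$ is $s_{\min}(M)$ and its pseudo-inverse is $M^+$. All graphs are simple, with vertex set $[n]=\{1,\dots,n\}$. The graph $G$ has adjacency matrix $A$, degrees $D_i$ and degree matrix $D=\diag(D_i)$. ``With high probability'' means with probability tending to one as $n\to\infty$, all other parameters being fixed. The letter $C$ denotes constants which do not depend on $n$ or on the corruption level, and which may change from line to line.

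\section{General model and examples}\label{sec:model}

\subsection{The planted partition model}\label{sec:pp}

We begin with the most studied case. Fix $q\ge2$ and $a,b>0$. The labels $\sigma_1,\dots,\sigma_n$ are independent and uniform on $[q]$. Given the labels, each pair $\{i,j\}$ is an edge independently with probability $\kappa(\sigma_i,\sigma_j)/n$, where $\kappa(c,c')=a$ if $c=c'$ and $\kappa(c,c')=b$ otherwise. Put
\[
d=\frac{a+(q-1)b}{q},\qquad \mu=\frac{a-b}{q}.
\]
The Kesten--Stigum condition is $\mu^2>d$. The accuracy of an estimator $\hat\sigma$ is
\[
\acc(\hat\sigma)=\max_{\pi}\frac1n\,\#\{i:\hat\sigma_i=\pi(\sigma_i)\},
\]
where $\pi$ ranges over the permutations of $[q]$.

The benchmark for the accuracy is defined on a tree. The root has a uniform label, each vertex has a Poisson$(d)$ number of children, and a child of a vertex with label $c$ has label $c'$ with probability $\kappa(c,c')/(qd)$. Each label at depth $h$ is independently kept with probability $\alpha$, and otherwise replaced by a uniform label. Let $p_h(\alpha)$ be the optimal probability of guessing the root label from the first $h$ generations of the tree and these noisy labels. Define
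\begin{equation}\label{eq:bench}
p_\star=\lim_{h\to\infty}p_h(1),\qquad p_{\rm BP}=\inf_{\alpha>0}\ \limsup_{h\to\infty}p_h(\alpha).
\end{equation}
Thus $p_{\rm BP}$ is the accuracy of belief propagation started from arbitrarily weak information.

\subsection{General model}

Let $x_1,\dots,x_n$ be independent hidden types with law $\rho$. Given the types, each pair is an edge of $G$ independently with probability $\kappa(x_i,x_j)/n$ \citep{BJR}.

\begin{assumption}\label{h:model}
The kernel $\kappa$ is nonnegative and has the form $\kappa(x,y)=\sum_{k=1}^N\mu_k\varphi_k(x)\varphi_k(y)$, where the $\varphi_k$ are bounded and orthonormal in $L^2(\rho)$, and $\mu_1\ge|\mu_2|\ge\dots\ge|\mu_N|$. Moreover $\inf_x\int\kappa(x,y)\rho(dy)>1$, and $\mu_k^2\ne\mu_1$ for all $k$.
\end{assumption}

In particular $\mu_1>1$. The eigenfunction $\varphi_k$ lies above the Kesten--Stigum threshold if $\mu_k^2>\mu_1$. We call a real number $t$ \emph{admissible} if $|t|<\mu_1^{-1/2}$, if $t\mu_k\neq1$ for all $k$, and if
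\[
\mathcal I=\{k:\ t\mu_k>1\}
\]
is nonempty. Every index above the threshold belongs to $\mathcal I$ for some admissible $t$. We put $r=|\mathcal I|$ and let $\Phi$ be the $n\times r$ matrix with entries $\varphi_k(x_i)/\sqrt n$, $k\in\mathcal I$.

\subsection{Examples}

\begin{example}[\textbf{Block models}]\label{ex:sbm}
There are finitely many types, each of positive probability, with arbitrary connection rates and a common expected degree. Then we may take $\varphi_1=1$, and the degrees carry no information about the types in the limit.
\end{example}

\begin{example}[\textbf{Degree correction}]\label{ex:dc}
A type is a pair $(\theta,c)$, where $c$ is uniform on $[q]$ and $\theta$ is an independent weight with an unknown law on a compact subset of $(0,\infty)$. The kernel is $\theta\theta'$ times the kernel of Section~\ref{sec:pp}. Its nonzero eigenvalues are $d\,\E\theta^2$ and $\mu\,\E\theta^2$.
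\end{example}

\begin{example}[\textbf{Mixed memberships}]\label{ex:mm}
The types lie in a simplex and $\kappa(x,y)=x^\top Qy$, for a symmetric matrix $Q$ with nonnegative entries.
\end{example}

\subsection{Corruptions}

We observe an \emph{$\eps$-corruption} of $G$: a graph $\tilde G$ which coincides with $G$ on all pairs avoiding some set of at most $\eps n$ vertices. The adversary chooses this set and all edges touching it after seeing $G$ and the types, but before the estimator draws its own random numbers. Adding or deleting $\eps n$ arbitrary edges is a special case.

\section{Estimation procedure}\label{sec:proc}

The Bethe Hessian of $G$ is
\[
H_G(t)=I-tA+t^2(D-I).
\]
We denote by $P=UU^\top$ the orthogonal projector onto its negative eigenspace, where the columns of $U$ are orthonormal eigenvectors. We first estimate $P$ and then the labels.

\subsection{Estimating the eigenspace}\label{sec:sdp}

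\paragraph{Pruning.} Let $\Delta=\lceil\eps^{-1/2}\rceil$ and start from $\tilde G$. As long as some vertex has degree larger than $\Delta$, select it together with $\Delta+1$ of its neighbors, and delete all edges touching the selected vertices. Call the resulting graph $G'$. A pruning step was used for the same purpose by \cite{DDHS}.

\paragraph{Convex program.} Given $t$, $\gamma>0$ and $K>0$, compute
\begin{equation}\label{eq:sdp}
\hat X\in\operatorname{argmin}\Big\{\ip{H_{G'}(t)+\gamma I}{X}:\ 0\preceq X\preceq I,\ \ X_{ii}\le K/n\ \text{ for all } i\Big\}.
\end{equation}
Let the columns of $\hat U$ be orthonormal eigenvectors of $\hat X$ for its eigenvalues larger than $1/2$. The rank $r$ need not be known. It is enough to solve \eqref{eq:sdp} up to an additive error $o(1)$, which takes polynomial time.

Up to sign, the dual of \eqref{eq:sdp} is
\[
\min\Big\{\tr L+\frac Kn\sum_iz_i:\ H_{G'}(t)+\gamma I+\diag(z)+L\succeq0,\ L\succeq0,\ z\ge0\Big\}.
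\]
It splits the negative part of the spectrum between node effects $z$, with an $\ell_1$ penalty, and a matrix $L$, with a nuclear norm penalty. The node effects absorb the localized eigenvectors created by the adversary. Learning a diagonal correction for this purpose was proposed as a heuristic by \cite{Zhang}.

\subsection{Estimating the labels}\label{sec:labels}

In the planted partition model we proceed as follows. The constants $\eta,t,\gamma,R,c_2,\alpha,h$ are chosen in Appendix~\ref{app:acc}, and $K=\eps^{-1/8}$.
\begin{enumerate}
\item Prune $\tilde G$ to obtain $G'$. Mark each pair of vertices independently with probability $\eta$. Let $G_1'$ and $G_2'$ consist of the unmarked and the marked edges of $G'$.
\item Compute $\hat U$ from \eqref{eq:sdp} with $G_1'$ in place of $G'$. If it does not have $r$ columns, return arbitrary labels. Otherwise let $\hat y_i=(1,\Pi_R(\sqrt n\,\hat U_i))\in\R^{r+1}$, where $\hat U_i$ is the $i$-th row of $\hat U$ and $\Pi_R$ is the projection onto the ball of radius $R$.
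\item Let $\pi_3=e^{-\eta d}(\eta d)^3/6$ and
\[
\hat T=\frac1{n\pi_3}\sum_{v}\operatorname{Sym}(\hat y_{w_1}\otimes\hat y_{w_2}\otimes\hat y_{w_3}),
\]
where $v$ ranges over the vertices with exactly three neighbors $w_1,w_2,w_3$ in $G_2'$, and $\operatorname{Sym}$ averages over their orderings. Let $\mathcal K$ be the compact set of $(r+1)\times q$ matrices whose $q$ singular values lie in $[c_2,1/c_2]$. Choose $\hat M=(\hat m_1,\dots,\hat m_q)$ in a fixed finite net of $\mathcal K$ so as to minimize $\|\hat T-q^{-1}\sum_c\hat m_c^{\otimes3}\|_F$.
\item Draw independent provisional labels $\hat\tau_i\in[q]$ with probability vectors
\begin{equation}\label{eq:tau}
q^{-1}\one+\alpha\,(I-q^{-1}\one\one^\top)\,\hat M^+\hat y_i .
\end{equation}
\item For each vertex $o$, consider its ball of radius $h$ in $G'$. If the ball does not induce a tree, output a uniform label. Otherwise give each vertex at depth $h$ the observation $\hat\tau_w$, where $w$ is chosen uniformly among its $G_2'$-neighbors outside the ball, or a uniform label if there is no such neighbor. Output the Bayes estimate $\hat\sigma_o$ for the tree problem of Section~\ref{sec:pp} with parameter $\alpha'=\alpha(1-e^{-\eta d})$, breaking ties at random.
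\end{enumerate}
The last step is computed by belief propagation. Refining a rough partition in this way is due to \cite{MNS16}. Steps 3 and 4 are a method of moments, which turns the eigenvectors into observations with a known noise law.

\section{Statistical guarantees}

\subsection{Upper bounds}\label{sec:upper}

Our first result concerns a fixed graph $G$. Let $0<|t|<1$, $0<\gamma\le1$, $\Lambda>0$ and $\delta_0>0$, and let $r\ge1$ be an integer.

\begin{assumption}\label{h:deg}
$\sum_iD_i^2\le\Lambda n$.
\end{assumption}
\begin{assumption}\label{h:sparse}
Every set $S$ of at most $\delta_0n$ vertices spans at most $(1+\gamma/4)|S|$ edges.
\end{assumption}
\begin{assumption}\label{h:gap}
$H_G(t)$ has exactly $r$ negative eigenvalues, and they are all at most $-2\gamma$.
\end{assumption}

\begin{theorem}\label{th:det}
Assume \Hyp{h:deg}--\ref{h:gap}. There are $C,\beta_0>0$, depending only on $t,\gamma,\Lambda,\delta_0,r$, with the following property. If $G'$ is any graph which differs from $G$ in at most $\eps_1n$ edges, and $K\ge r/\delta_0$, then every solution of \eqref{eq:sdp} satisfies
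\[
\|\hat X-P\|_F^2\le C\big(K^{-\beta_0/2}+K\eps_1\big).
\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:det}.
\end{proof}

The theorem has no incoherence assumption. We show that \Hyp{h:deg}--\ref{h:gap} already force the negative eigenvectors to be spread out. The next two lemmas verify the hypotheses.

\begin{lemma}\label{lem:prune}
Assume \Hyp{h:deg}. For every $\eps$-corruption of $G$, the pruned graph $G'$ differs from $G$ in at most $C\eps^{1/4}n$ edges, where $C$ depends only on $\Lambda$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:prune}.
\end{proof}

\begin{lemma}\label{lem:random}
Assume \Hyp{h:model} and let $t$ be admissible. There are $c_0,\gamma_0\in(0,1]$ such that, for each $\gamma\in(0,\gamma_0]$ and suitable constants $\Lambda,\delta_0$, with high probability $G$ satisfies \Hyp{h:deg}--\ref{h:gap} with $r=|\mathcal I|$, and $s_{\min}(U^\top\Phi)\ge c_0$.
\end{lemma}
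\begin{proof}
See Appendix~\ref{app:random}.
\end{proof}

Related statements for block models with a common expected degree appear in \cite{MRW} and \cite{SZ}. Combining the three results gives the following guarantee.

\begin{theorem}\label{th:general}
Assume \Hyp{h:model}, let $t$ be admissible and let $\gamma\in(0,\gamma_0]$. There are $C,\beta,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $K=\eps^{-1/8}$. With high probability, simultaneously for all $\eps$-corruptions of $G$, the matrix $\hat U$ has $r$ columns,
\begin{equation}\label{eq:close}
\min_{O^\top O=I}\|\hat U-UO\|_F\le C\eps^\beta,
\end{equation}
and $s_{\min}(\hat U^\top\Phi)\ge c_0/2$.
\end{theorem}
\begin{proof}
Theorem~\ref{th:det} with $\eps_1=C\eps^{1/4}$ gives $\|\hat X-P\|_F\le C\eps^\beta<1/2$ for small $\eps$. By Weyl's inequality, exactly $r$ eigenvalues of $\hat X$ exceed $1/2$. Since $\hat U\hat U^\top$ is an orthogonal projector nearest to $\hat X$, we have $\|\hat U\hat U^\top-P\|_F\le2\|\hat X-P\|_F$. In terms of the principal angles $\vartheta_j$,
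\[
\min_O\|\hat U-UO\|_F^2=2\sum_j(1-\cos\vartheta_j)\le2\sum_j\sin^2\vartheta_j=\|\hat U\hat U^\top-P\|_F^2 .
\]
This proves \eqref{eq:close}. The last claim follows from Lemma~\ref{lem:random}, because $\|\Phi\|\to1$ in probability.
\end{proof}

\subsection{Optimal accuracy}\label{sec:opt}

\begin{theorem}\label{th:acc}
Consider the planted partition model with $q\ge2$ and $\mu^2>d$. For every $\delta>0$ there are $\eps>0$ and a choice of the constants such that the polynomial-time procedure of Section~\ref{sec:labels} satisfies
\[
\liminf_{n\to\infty}\E[\acc(\hat\sigma)]\ge p_{\rm BP}-\delta
\]
against every adversary producing $\eps$-corruptions.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:acc}.
\end{proof}

For $q=2$, two known results show that this bound is tight. \cite{MNS16} proved that every estimator, even one with unlimited computing time and access to $G$ itself, satisfies $\limsup_n\E[\acc(\hat\sigma)]\le p_\star$. \cite{YP} proved that $p_h(\alpha)\to p_\star$ as $h\to\infty$ for every $\alpha>0$, so that $p_{\rm BP}=p_\star$.

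\begin{corollary}\label{cor:opt}
Let $q=2$ and $(a-b)^2>2(a+b)$. For every $\delta>0$ there are $\eps>0$ and a polynomial-time estimator whose asymptotic expected accuracy under $\eps n$ node corruptions is within $\delta$ of the best accuracy achievable by any estimator on the uncorrupted graph.
\end{corollary}

For $q\ge3$, Theorem~\ref{th:acc} matches belief propagation with weak side information. This benchmark is known to be optimal when the signal-to-noise ratio is large enough \citep{GP}. We make no claim of optimality for other parameters.

\subsection{Examples}\label{sec:examples}

We assume \Hyp{h:model} throughout this section. In Example~\ref{ex:sbm}, suppose that $\mu_2^2>\mu_1$ and choose $t$ with $2\in\mathcal I$. Take a unit vector $z$ in the range of $\hat U$. If $t>0$, then $1\in\mathcal I$ and $r\ge2$, and we take $z$ orthogonal to $\one$. By Theorem~\ref{th:general}, $|\sum_iz_i\varphi_k(x_i)|\ge c_0\sqrt{n/(4r)}$ for some $k\ge2$. Let $y$ be the vector $\sqrt nz$ clipped to $[-R,R]$. By \eqref{eq:close} and Lemma~\ref{lem:deloc} below, $\|y/\sqrt n-z\|$ is arbitrarily small for large $R$ and small $\eps$. Now put each vertex $i$ in a set $S$ with probability $(1+y_i/R)/2$. With high probability, $|n^{-1}\sum_{i\in S}\varphi_k(x_i)|$ is bounded away from zero. Since $\varphi_k$ has mean zero, the densities of $S$ in two of the communities differ by a constant. This is weak recovery in the sense of \cite{AS}, under node corruptions.

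In Example~\ref{ex:dc}, the range of $\hat U$ is correlated with every vector $(\theta_if(c_i))_i$, with $f\ne0$ of mean zero, as soon as $\mu^2\,\E\theta^2>d$. The weights are never estimated. In Example~\ref{ex:mm}, the same holds for every eigenfunction above the threshold.

\section{Conclusion}

Above the Kesten--Stigum threshold, a convex program undoes the effect of corrupted nodes on the informative eigenspace of a sparse graph, up to a power of the corruption level. For two communities, robustness therefore costs no accuracy in the limit $\eps\to0$.

We have not optimized the constants. The exponent $\beta$ depends on the model, and we do not determine the exact rate at which the accuracy approaches $p_\star$. It would also be useful to choose $t$ and $\gamma$ from the data.

\newpage
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}
\appendix

\section{Proof of Theorem \ref{th:det}}\label{app:det}

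The proof has three steps. We show that $H=H_G(t)$ is almost positive on small sets, deduce that its negative eigenvectors are close to bounded vectors, and compare $\hat X$ with the resulting feasible point. We use the identity
\begin{equation}\label{eq:form}
\ip{v}{Hv}=(1-t^2)\|v\|^2+\sum_{\{i,j\}\in G}\big[t^2(v_i^2+v_j^2)-2tv_iv_j\big].
\end{equation}
Put $\nu_i=1+D_i$, $\nu(S)=\sum_{i\in S}\nu_i$ and $\|v\|_\nu^2=\sum_i\nu_iv_i^2$. Then $|\ip v{Hv}|\le2\|v\|_\nu^2$, and \Hyp{h:deg} gives $\nu([n])\le Cn$.

\begin{lemma}\label{lem:small}
Assume \Hyp{h:sparse} and put $c_1=t^2\gamma/5$. If $v$ has at most $\delta_0n$ nonzero coordinates, then
\[
\ip v{Hv}\ge-\gamma\|v\|^2+c_1\sum_iD_iv_i^2 .
\]
\end{lemma}
\begin{proof}
Let $S$ be the support of $v$. By \Hyp{h:sparse}, any $m$ edges inside $S$ touch at least $m/(1+\gamma/4)$ vertices. By the fractional form of Hall's theorem, each edge $\{i,j\}$ inside $S$ can therefore be given weights $\omega_{ij},\omega_{ji}\ge0$ with sum $1$, in such a way that $\sum_j\omega_{ij}\le1+\gamma/4$ for all $i$.

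Let $p=t^2/(1+\gamma/4)$ and $s=1-t^2+\gamma/2$. Then $t^2-p\ge c_1$ and $p\ge t^2-\gamma/4$. Hence
\[
(p+s\omega_{ij})(p+s\omega_{ji})\ge p(p+s)\ge p(1+\gamma/4)=t^2 ,
\]
and so $2tv_iv_j\le(p+s\omega_{ij})v_i^2+(p+s\omega_{ji})v_j^2$. For edges not inside $S$ we have $v_iv_j=0$. Substituting in \eqref{eq:form},
\[
\ip v{Hv}\ge\big[1-t^2-s(1+\gamma/4)\big]\|v\|^2+c_1\sum_iD_iv_i^2 .
\]
The bracket equals $-\gamma/2-s\gamma/4$, which is at least $-\gamma$ because $s\le3/2$.
\end{proof}

The next lemma is a discrete version of the truncation and hole-filling arguments of elliptic regularity theory.

\begin{lemma}\label{lem:deloc}
Assume \Hyp{h:deg}--\ref{h:sparse}. Let $u$ be a unit eigenvector of $H$ with eigenvalue $\lambda\le-2\gamma$, and let $F(\theta)=\sum_i\nu_i(|u_i|-\theta)_+^2$. There are $C,\beta_0>0$, depending only on $t,\gamma,\Lambda,\delta_0$, such that $|\lambda|\le C$ and
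\[
F(\theta)\le C(n\theta^2)^{-\beta_0}\qquad\text{for all }\theta\ge\theta_0:=(\delta_0n)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Fix $\theta\ge\theta_0$. Let $w$ be the vector $u$ clipped to $[-\theta,\theta]$, and let $v=u-w$. Then $F(\theta)=\|v\|_\nu^2$. The support $S_\theta=\{i:|u_i|>\theta\}$ of $v$ has at most $\theta^{-2}\le\delta_0n$ elements.

Since $v_iw_i\ge0$, we have $\ip v{Hu}=\lambda\ip vu\le-2\gamma\|v\|^2$. The diagonal of $H$ is positive and $|w_j|\le\theta$, so $\ip v{Hw}\ge-\theta\sum_iD_i|v_i|$. Apply Lemma~\ref{lem:small} to $\ip v{Hv}=\ip v{Hu}-\ip v{Hw}$. As $c_1\le\gamma$, we obtain
\[
c_1F(\theta)\le\gamma\|v\|^2+c_1\sum_iD_iv_i^2\le\theta\sum_iD_i|v_i|\le\theta\sqrt{\nu(S_\theta)F(\theta)} .
\]
Therefore
\begin{equation}\label{eq:reverse}
c_1^2F(\theta)\le\theta^2\nu(S_\theta).
\end{equation}
In particular $F(\theta_0)\le C$. It follows that $\|u\|_\nu\le F(\theta_0)^{1/2}+\theta_0\nu([n])^{1/2}\le C$, and so $|\lambda|\le C$.

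For $i\in S_\theta$ we have $(|u_i|-\theta/2)^2-(|u_i|-\theta)^2\ge\theta^2/4$. With \eqref{eq:reverse}, this gives
\[
F(\theta/2)\ge F(\theta)+\theta^2\nu(S_\theta)/4\ge(1+c_1^2/4)F(\theta).
\]
Hence $F(2^j\theta_0)\le C(1+c_1^2/4)^{-j}$ for all $j\ge0$. Since $F$ is nonincreasing, the claim follows with $4^{\beta_0}=1+c_1^2/4$.
\end{proof}

We now prove the theorem. Put $Q=H+\gamma I$ and $Q'=H_{G'}(t)+\gamma I$.

\paragraph{A feasible point.} Let $\theta=\sqrt{K/(rn)}\ge\theta_0$, and let $W$ be the matrix $U$ with its entries clipped to $[-\theta,\theta]$. Denote by $u_k$ the columns of $U$, by $\lambda_k$ their eigenvalues and by $v_k$ the columns of $U-W$. By Lemma~\ref{lem:deloc},
\[
\zeta^2:=\sum_k\|v_k\|_\nu^2\le CK^{-\beta_0}\le C .
\]
The rows of $W$ have squared norm at most $K/n$, and $\|W\|\le1+\zeta$. Thus $X_0=WW^\top/(1+\zeta)^2$ is feasible in \eqref{eq:sdp}. Moreover,
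\[
\big|\ip Q{WW^\top}-\ip QP\big|=\Big|-2\sum_k(\lambda_k+\gamma)\ip{u_k}{v_k}+\sum_k\ip{v_k}{Qv_k}\Big|\le C\zeta .
\]
Since $|\ip QP|\le C$, we conclude that
\begin{equation}\label{eq:feasible}
\ip Q{X_0}\le\ip QP+CK^{-\beta_0/2}.
\end{equation}

\paragraph{Effect of the corruptions.} Every feasible $X$ satisfies $|X_{ij}|\le K/n$. Changing one edge changes four entries of the Bethe Hessian, each by at most $1$. Hence $|\ip{Q-Q'}X|\le4K\eps_1$, and the optimality of $\hat X$ yields
\begin{equation}\label{eq:opt}
\ip Q{\hat X}\le\ip Q{X_0}+8K\eps_1 .
\end{equation}

\paragraph{Curvature.} We argue as in \cite{VCLR}. By \Hyp{h:gap}, the eigenvalues of $Q$ are at most $-\gamma$ on the range of $P$ and at least $\gamma$ on its orthogonal complement. Since $0\preceq\hat X\preceq I$,
\[
\ip Q{\hat X-P}\ge\gamma\ip P{I-\hat X}+\gamma\ip{I-P}{\hat X}=\gamma\big(r-2\ip P{\hat X}+\tr\hat X\big)\ge\gamma\|\hat X-P\|_F^2 .
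\]
Together with \eqref{eq:feasible} and \eqref{eq:opt}, this proves the theorem.\qed

\section{Proof of Theorem \ref{th:acc}}\label{app:acc}

We define an ideal procedure, which uses the uncorrupted graph, and compute its accuracy. We then couple it with the actual procedure.

\paragraph{Choice of the constants.} Fix $\eta>0$ with $(1-\eta)\mu^2>d$. Let $G_1$ and $G_2$ consist of the unmarked and the marked edges of $G$. The graph $G_1$ has kernel $(1-\eta)\kappa$, whose eigenvalues are $(1-\eta)d$ and, with multiplicity $q-1$, $(1-\eta)\mu$. Since $|\mu|<d$, we have $(1-\eta)d>1$, and \Hyp{h:model} holds. Choose $t$ admissible for this kernel with $t(1-\eta)\mu>1$, and take $\gamma=\gamma_0$. Then $r=q$ if $\mu>0$, and $r=q-1$ if $\mu<0$.

In this appendix $U$ refers to $H_{G_1}(t)$. Let $\mathcal G$ be the event that the conclusions of Lemma~\ref{lem:random} hold for $G_1$ and that all communities have size within $n^{2/3}$ of $n/q$. It depends only on $(\sigma,G_1)$ and has high probability. Define
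\[
y_i=(1,\Pi_R(\sqrt n\,U_i)),\qquad m_c=\frac1{nd}\sum_{i=1}^n\kappa(c,\sigma_i)\,y_i,\qquad M=(m_1,\dots,m_q).
\]

We claim that $M\in\mathcal K$ on $\mathcal G$, for suitable $R,c_2$ and large $n$. Let $g:[q]\to\R$ have mean square $1$, and write $g=\bar g+f$, where $\bar g$ is its mean. Consider first the vector
\[
\frac1n\sum_ig(\sigma_i)\,(1,\sqrt n\,U_i).
\]
If $\mu>0$, its last $r$ coordinates have norm at least $c_0$, by Lemma~\ref{lem:random}. If $\mu<0$, they have norm at least $c_0\sqrt{1-\bar g^2}-|\bar g|$, while the first coordinate is $\bar g+o(1)$. In both cases the vector has norm at least $c_0/4$. By Lemma~\ref{lem:deloc},
\[
\frac1n\sum_i\|\sqrt n\,U_i-\Pi_R(\sqrt n\,U_i)\|^2\le CR^{-2\beta_0}
\]
for large $R$. We may thus fix $R$ so that $\|n^{-1}\sum_ig(\sigma_i)y_i\|\ge c_0/8$ for all such $g$. The matrix $(\kappa(c,c'))$ is invertible because $\mu\ne0$. Hence $s_{\min}(M)$ is bounded below by a positive constant. The norm of $M$ is bounded, so the claim holds for some $c_2\in(0,1]$.

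Put $\alpha=c_2/(q(1+R))$. Then \eqref{eq:tau} is a probability vector for every matrix in $\mathcal K$. By \eqref{eq:bench}, we can fix $h\ge1$ with $p_h(\alpha')\ge p_{\rm BP}-\delta/2$. The mesh of the net and $\eps$ are chosen last.

\paragraph{The ideal procedure.} On $\mathcal G$, draw independent labels $\tau_i$ from \eqref{eq:tau} with $M,y_i$ in place of $\hat M,\hat y_i$. Run step 5 with $G,G_2,\tau$ in place of $G',G_2',\hat\tau$, and call the output $\sigma^\circ$. Outside $\mathcal G$, define $\sigma^\circ$ arbitrarily. We show that, for a uniform vertex $o$,
\begin{equation}\label{eq:ideal}
\mathbb P(\sigma_o^\circ=\sigma_o)\to p_h(\alpha').
\end{equation}

Given $(\sigma,G_1)$, the pairs which are not edges of $G_1$ belong to $G_2$ independently, with probabilities $(1+O(1/n))\,\eta\kappa(\sigma_i,\sigma_j)/n$. On $\mathcal G$, each vertex lies in only $O(\sqrt n)$ edges of $G_1$, by \Hyp{h:deg}. Now condition also on $o$ and on the marked edges of its ball of radius $h$ in $G$. This reveals only pairs which lie inside the ball or have an endpoint at depth less than $h$. The pairs joining a vertex at depth $h$ to a vertex outside the ball keep their law.

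The size of the ball is tight, so we may suppose that it is bounded. Each vertex $v$ at depth $h$ then has, independently, a $G_2$-neighbor outside the ball with probability $1-e^{-\eta d}+o(1)$. The law of the selected neighbor $w$ is within $o(1)$, in total variation, of the weights $\kappa(\sigma_v,\sigma_w)/(nd)$. The selected neighbors are distinct with probability $1-o(1)$. Since $M^+M=I$, the law of $\tau_w$ is, up to $o(1)$,
\[
q^{-1}\one+\alpha(I-q^{-1}\one\one^\top)M^+m_{\sigma_v}=\alpha\,e_{\sigma_v}+(1-\alpha)\,q^{-1}\one ,
\]
where $e_c$ is the $c$-th basis vector. So, up to $o(1)$ in total variation, the observations at depth $h$ are independent given the labeled ball, and have the noise law of Section~\ref{sec:pp} with parameter $\alpha'$. The labeled ball converges in law to the first $h$ generations of the tree. This proves \eqref{eq:ideal}.

\paragraph{The moment estimate.} Let $T$ be the tensor of step 3 computed from $G_2$ and $(y_i)$. Condition on $(\sigma,G_1)\in\mathcal G$, so that the $y_i$ are fixed and bounded. A vertex $v$ has three $G_2$-neighbors with probability $\pi_3+o(1)$. Given this event, the three neighbors, in random order, are within $o(1)$ in total variation of independent draws with weights $\kappa(\sigma_v,\sigma_w)/(nd)$. The conditional mean of $T$ is therefore $q^{-1}\sum_cm_c^{\otimes3}+o(1)$. Each pair is an edge with probability $O(1/n)$ and changes $T$ by $O(1/n)$. By the Efron--Stein inequality, the conditional variance of each entry is $O(1/n)$. Thus, in probability,
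\begin{equation}\label{eq:moment}
\Big\|T-\frac1q\sum_cm_c^{\otimes3}\Big\|_F\to0 .
\end{equation}

\paragraph{Comparison with the actual procedure.} With high probability $G$ satisfies \Hyp{h:deg}. By Lemma~\ref{lem:prune}, $G'$ and $G$ then differ in at most $C\eps^{1/4}n$ edges, and so do $G_j'$ and $G_j$ for $j=1,2$. As in the proof of Theorem~\ref{th:general}, Theorem~\ref{th:det} gives an orthogonal matrix $O$ with $\|\hat U-UO\|_F\le C\eps^\beta$. We may assume $\beta\le1/4$.

The matrix $O$ may depend on the adversary. However, replacing $U$ by $UO$ applies one orthogonal map to all the $y_i$ and $m_c$. This changes neither the vectors $M^+y_i$, nor the singular values of $M$, nor the norm in \eqref{eq:moment}. In particular the ideal procedure is unchanged, and we may take $O=I$.

Since $\Pi_R$ is a contraction, $\sum_i\|\hat y_i-y_i\|^2\le C\eps^{2\beta}n$. Each modified edge affects at most two terms of the sum in step 3. Using \Hyp{h:deg} and the Cauchy--Schwarz inequality,
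\[
\|\hat T-T\|_F\le C\eps^{1/4}+\frac Cn\sum_iD_i\|\hat y_i-y_i\|\le C\eps^\beta .
\]
A sum of the third tensor powers of $q$ linearly independent real vectors determines these vectors up to order \citep{Kru}. The map $M\mapsto\sum_cm_c^{\otimes3}$ is therefore continuous and injective on the compact set $\mathcal K$ modulo column permutations, and its inverse is uniformly continuous. Let $\omega>0$. If $\eps$ and the mesh of the net are small enough, \eqref{eq:moment} shows that with high probability there is a permutation $\pi$ such that $\|\hat m_{\pi(c)}-m_c\|\le\omega$ for all $c$. The pseudo-inverse is Lipschitz on $\mathcal K$. Consequently the total variation distances between the conditional laws of $\hat\tau_i$ and $\pi(\tau_i)$ sum to at most $C(\omega+\eps^\beta)n$.

Condition on everything drawn before step 4, and couple $\hat\tau_i$ with $\pi(\tau_i)$ optimally, independently for each $i$. The ideal procedure keeps its law under this coupling. Let $Z$ be the set of vertices $i$ such that $\hat\tau_i\ne\pi(\tau_i)$, or such that $i$ is an endpoint of an edge on which $G$ and $G'$ differ. If one of the high probability events above fails, put $Z=[n]$. Then
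\[
\E|Z|\le\big(C\omega+C\eps^\beta+o(1)\big)n .
\]
Let $\mathcal B(o)$ be the ball of radius $h+1$ around $o$ in $G$. Suppose that it avoids $Z$. Then step 5 sees the same graph in both procedures, and the same provisional labels up to $\pi$. The Bayes rule is equivariant under permutations of the labels, so its random choices can be coupled to give $\hat\sigma_o=\pi(\sigma_o^\circ)$. The expected number of remaining vertices is at most
\[
\E\sum_{z\in Z}|\mathcal B(z)|\le\Big(\E|Z|\cdot\E\sum_{z\in[n]}|\mathcal B(z)|^2\Big)^{1/2}\le C_h\big(\omega+\eps^\beta+o(1)\big)^{1/2}n .
\]
Here we used that ball sizes are dominated by a branching process with binomial offspring of bounded mean. With \eqref{eq:ideal}, we obtain
\[
\liminf_n\E[\acc(\hat\sigma)]\ge p_h(\alpha')-C_h(\omega+\eps^\beta)^{1/2}.
\]
It remains to take $\omega$ small, and then the mesh and $\eps$ small.\qed

\section{Proof of Lemma \ref{lem:prune}}\label{app:prune}

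The stars selected during pruning are vertex-disjoint. Each one contains a corrupted vertex, or has a center whose degree in $G$ exceeds $\Delta$. By \Hyp{h:deg}, at most $\Lambda n/\Delta^2\le\Lambda\eps n$ vertices have such a degree. The set $S$ of vertices which are corrupted or selected therefore satisfies
\[
|S|\le\eps n+(\Delta+2)(1+\Lambda)\eps n\le C\sqrt\eps\,n .
\]
An edge of $G$ which is absent from $G'$ touches $S$. The number of these edges is at most $\sum_{i\in S}D_i\le(|S|\Lambda n)^{1/2}\le C\eps^{1/4}n$. An edge of $G'$ which is absent from $G$ touches a corrupted vertex. Since $G'$ has maximum degree at most $\Delta$, there are at most $\Delta\eps n\le2\sqrt\eps\,n$ of these.\qed

\section{Proof of Lemma \ref{lem:random}}\label{app:random}

Let $\mathcal T$ be the random tree whose root has a type with law $\rho$, and in which the types of the children of a vertex of type $x$ form a Poisson process with intensity $\kappa(x,y)\rho(dy)$. We use the standard law of large numbers for local statistics. Let $f$ be a function of the typed neighborhood of fixed radius, bounded by a polynomial in its size. Then, in probability,
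\begin{equation}\label{eq:lln}
\frac1n\sum_if(G,i)\to\E f(\mathcal T).
\end{equation}
Indeed, the neighborhoods of two fixed vertices can be coupled with two independent copies of $\mathcal T$ with probability $1-o(1)$, and their sizes have bounded moments of all orders because $\kappa$ is bounded. So the mean of the left side converges and its variance tends to zero. In particular, \Hyp{h:deg} holds with high probability.

\paragraph{Small sets.} By a union bound, the probability that some set of $s$ vertices spans more than $(1+\gamma/4)s$ edges is at most $\{C(s/n)^{\gamma/4}\}^s$. For small $\delta_0$, the sum of these bounds over $s\le\delta_0n$ tends to zero. This gives \Hyp{h:sparse}.

\paragraph{At most $r$ negative eigenvalues.} The non-backtracking matrix $B$ is indexed by the oriented edges, with $B_{(i,j),(k,l)}=1$ if $j=k$ and $l\ne i$, and $0$ otherwise. The following result is due to \cite{BLM} for block models with a common expected degree, and to \cite{SM} for low-rank matrices of edge probabilities. We apply it conditionally on the types. The nonzero eigenvalues of $(\kappa(x_i,x_j)/n)$ converge to the $\mu_k$, and the corresponding unit eigenvectors have entries $O(n^{-1/2})$.

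\begin{proposition}\label{prop:nb}
Under \Hyp{h:model}, with high probability the eigenvalues of $B$, counted with algebraic multiplicity, consist of one eigenvalue $\mu_k+o(1)$ for each $k$ with $\mu_k^2>\mu_1$, and of other eigenvalues of modulus at most $\sqrt{\mu_1}+o(1)$.
\end{proposition}

We pass from $B$ to the Bethe Hessian as in \cite{MRW}. If $G$ has $m$ edges, the formula of \cite{Bass} reads
\[
\det(I-sB)=(1-s^2)^{m-n}\det H_G(s),\qquad|s|<1 .
\]
Since $H_G(0)=I$, each ordered eigenvalue of $H_G(s)$ which is negative at $s=t$ vanishes at some point strictly between $0$ and $t$. The eigenvalues are Lipschitz in $s$. Hence, if $j$ of them vanish at $s_0$, the determinant has a zero of order at least $j$ there, and $1/s_0$ is an eigenvalue of $B$ of multiplicity at least $j$. The number of negative eigenvalues of $H=H_G(t)$ is thus at most the number of real eigenvalues $z$ of $B$ with $tz>1$. By Proposition~\ref{prop:nb} and the admissibility of $t$, this number is at most $r$ with high probability.

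\paragraph{Test vectors.} Like \cite{MRW}, we build test vectors from non-backtracking walks. We combine the walk lengths so that $H$ maps each test vector close to a negative multiple of an eigenfunction.

Fix $k\in\mathcal I$ and write $\varphi=(\varphi_k(x_i))_i$. Let $w_\ell(i)$ be the sum of $\varphi$ over the endpoints of the non-backtracking walks of length $\ell$ from $i$. Then $w_0=\varphi$, and
\[
Aw_0=w_1,\qquad Aw_1=w_2+Dw_0,\qquad Aw_\ell=w_{\ell+1}+(D-I)w_{\ell-1}\quad(\ell\ge2).
\]
For any finitely supported sequence $(a_\ell)_{\ell\ge0}$, with $a_{-1}=0$, these relations give
\begin{equation}\label{eq:rec}
H\sum_\ell a_\ell w_\ell=-ta_1w_0+\sum_\ell(a_\ell-ta_{\ell-1})w_\ell-t\sum_\ell(a_{\ell+1}-ta_\ell)(D-I)w_\ell .
\end{equation}
Put $\xi_\ell=w_{\ell+1}-\mu_kw_\ell$ and, for an integer $L\ge2$,
\[
\psi=\varphi+\sum_{\ell<L}t^{\ell+1}\xi_\ell=(1-t\mu_k)\sum_{\ell<L}t^\ell w_\ell+t^Lw_L .
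\]
By \eqref{eq:rec},
\begin{equation}\label{eq:res}
H\psi=-g_k\varphi+e,\qquad g_k=(1-t^2)(t\mu_k-1)>0,\qquad e=-t^{L+1}\xi_L+t^{L+2}(D-I)\xi_{L-1}.
\end{equation}

We evaluate these quantities at the root of $\mathcal T$. Let $Z_\ell$ be the size of generation $\ell$, and let $T_\kappa$ be the integral operator with kernel $\kappa$. Since $T_\kappa\varphi_k=\mu_k\varphi_k$, the variable $\xi_\ell$ has mean zero given generations $0,\dots,\ell$. Its conditional variance is the sum of $T_\kappa(\varphi_k^2)$ over generation $\ell$, which is at most $CZ_\ell$. A vertex of type $x$ has on average $T_\kappa^j1(x)\le C\mu_1^j$ descendants after $j$ generations. The degree of the root is $Z_1$. Therefore
\[
\E[\xi_\ell^2]\le C\mu_1^\ell\quad(\ell\ge0),\qquad
\E[(Z_1-1)^2\xi_\ell^2]\le C\,\E[(Z_1-1)^2Z_1]\,\mu_1^{\ell-1}\le C\mu_1^\ell\quad(\ell\ge1).
\]
The variables $\xi_\ell$ are orthogonal to one another and to every function of the type of the root.

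Let $\Psi$ and $E$ be the $n\times r$ matrices with columns $\psi/\sqrt n$ and $e/\sqrt n$, for $k\in\mathcal I$, and let $\Gamma=\diag(g_k)$. Recall that $t^2\mu_1<1$. By \eqref{eq:lln} and \eqref{eq:res}, there is a constant $C_1$, independent of $L$, such that for each fixed $L$, with high probability,
\[
H\Psi=-\Phi\Gamma+E,\qquad\Psi^\top\Phi=I+o(1),\qquad\|\Psi\|\le C_1,\qquad\|E\|\le C_1(t^2\mu_1)^{L/2}.
\]
Let $g=\min_kg_k$, and fix $L$ so large that $C_1\|E\|\le g/4$. For every unit vector $z\in\R^r$,
\begin{equation}\label{eq:neg}
\ip{\Psi z}{H\Psi z}\le-g+o(1)+g/4\le-g/2 .
\end{equation}
In particular $\Psi$ has rank $r$. By the min--max principle, $H$ has $r$ eigenvalues which are at most $-g/(2C_1^2)$. As there are at most $r$ negative eigenvalues, \Hyp{h:gap} holds for all $\gamma\le\gamma_0:=\min\{1,g/(4C_1^2)\}$.

Finally, $H$ commutes with $P$ and is positive semidefinite on the range of $I-P$. Hence
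\[
\ip{\Psi z}{H\Psi z}\ge\ip{\Psi z}{PH\Psi z}\ge-C_1\big(\|P\Phi\Gamma z\|+\|E\|\big).
\]
Comparing with \eqref{eq:neg} gives $\|U^\top\Phi\Gamma z\|=\|P\Phi\Gamma z\|\ge g/(4C_1)$ for every unit vector $z$. Thus $s_{\min}(U^\top\Phi)\ge c_0$ with $c_0=\min\{1,g/(4C_1\|\Gamma\|)\}$.\qed

\end{document}
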